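\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assump}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\ii{{\rm i}}
\def\poly{{\rm poly}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Volume and sampling under a fixed number of quadratic constraints:\\ Strong duality and a polynomial-time algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set in $\R^n$ defined by a fixed number of quadratic inequalities can be tested for emptiness in polynomial time, and a quadratic function can be minimized over it when one constraint is an ellipsoid. We settle the counting counterpart of these results. We show that the volume of any such bounded set, convex or not, can be computed to relative error $2^{-b}$ in deterministic time polynomial in the input size and in $b$. A point can be sampled to total variation error $2^{-b}$ within a bound of the same form. Both statements extend to Gaussian measures, and to Gibbs measures whose potential is a Lipschitz semialgebraic function of the quadratics. Our approach carries the duality theory of $\rho$-regularization subproblems from minimization over to integration. At imaginary multipliers, the Lagrange dual function yields an exact formula for a smoothed version of the integral, in fixed dimension and with an algebraic integrand. We then prove that integrals of this kind can be evaluated to $b$ bits in polynomial time. Finally, we specialize the results to Boolean combinations of quadratic inequalities and to Fisher--Bingham distributions.
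\end{abstract}

\section{Introduction}

Quadratic models with few quadratic constraints are among the rare nonconvex problems that can be solved globally in high dimension. The basic example is the trust-region subproblem. Zeng and Pong \cite{ZP} studied it as a member of the family of $\rho$-regularization subproblems ($\rho$RS)
\begin{equation}\label{rhoRS}
\inf_x\ 2g^Tx+x^THx+\rho(\|x\|^2).
\end{equation}
More generally, let $q=(q_1,\ldots,q_k)$ with $q_j(x)=x^TH_jx+2g_j^Tx+c_j$ and $H_j$ symmetric, and for some $l\le k$ let
\begin{equation}\label{setS}
S:=\{x\in\R^n:\ q_j(x)<0,\ j=1,\ldots,l\}.
\end{equation}
When $k$ is fixed, polynomial-time algorithms are known for the feasibility of quadratic systems \cite{Barvinok,GP}, for quadratic minimization when one constraint is an ellipsoid \cite{Bienstock}, and for the Betti numbers of the solution set \cite{BaPaRo}.

In this paper, we ask whether such sets can also be \emph{measured} and \emph{sampled} in polynomial time. We consider
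\begin{equation}\label{Z}
Z:=\int_S e^{-\rho(q(x))}\,dx,\qquad \mu(dx):=Z^{-1}\,1_S(x)\,e^{-\rho(q(x))}\,dx,
\end{equation}
where $\rho:\R^k\to\R$. The choice $\rho=0$ gives the volume of $S$. Other choices give conditioned Gaussian measures and the Gibbs measures of \eqref{rhoRS}. We work in the Turing model under the following assumptions.

\begin{assump}\label{as:one}
The coefficients of $q$ are rational, and an integer $R$ is given such that $\|x\|<R$ for all $x\in S$.
\end{assump}
\begin{assump}\label{as:two}
The function $\rho$ is semialgebraic and is given by a description of its graph. An integer $K\ge1$ is given such that $|\rho(0)|\le K$ and $\rho$ is $K$-Lipschitz for $\|\cdot\|_1$.
\end{assump}

\noindent No convexity is assumed. The set $S$ may be disconnected and may have exponentially small volume. Our main results, Theorems~\ref{thm:Z} and \ref{thm:sample}, state that for each fixed $k$ one can compute $\log Z$ to within $2^{-b}$, and sample $\mu$ to within $2^{-b}$ in total variation, in time polynomial in the input size and $b$.

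Earlier work on \eqref{Z} follows two main routes.
\begin{itemize}
\item One route uses convexity or independence. Random walks estimate the volume of a convex body to relative error $\epsilon$ in time polynomial in $n$ and $1/\epsilon$ \cite{DFK}. For a Gaussian vector conditioned on \emph{one} quadratic inequality, Canonne, De and Servedio \cite{CDS} diagonalize the quadratic and obtain relative-error counting and sampling, again in time polynomial in $1/\epsilon$. Rejection samplers are available for quadratic exponents on the sphere \cite{KGM,GLLR}. Several quadratics, however, need not be simultaneously diagonalizable.
\item The other route works with the joint law of $q(x)$. Fourier inversion formulas for this law are classical \cite{Imhof,Shephard}, and Barvinok and Rudelson \cite{BR} use one to prove that certain quadratic systems are solvable. De, Diakonikolas and Servedio \cite{DDS} use a central limit theorem to approximate, deterministically, the probability of a Boolean combination of $k$ quadratic inequalities to \emph{additive} error $\epsilon$. Their algorithm, and a direct discretization of an inversion formula, take time at least a power of $1/\epsilon$. This is exponential if the set to be measured is exponentially small.
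\end{itemize}
To our knowledge, the problem was open for general nonconvex systems even if one allows randomization and an error of a constant factor. The dependence on $\log(1/\epsilon)$ rather than $1/\epsilon$ also improves on \cite{DFK,CDS} for the instances of \eqref{Z} that they cover.

We follow the second route, guided by the analysis of \eqref{rhoRS} in \cite{ZP}. That analysis has three steps. The argument of $\rho$ becomes a separate variable; its link with $x$ is dualized; and $x$ is eliminated through a Schur complement in the bordered matrix of Rendl and Wolkowicz \cite{RW}. For minimization, this scheme already has a duality gap with two ellipsoidal constraints; see, for example, \cite{BA}. We show that the same three steps are exact for every $k$ once minimization is replaced by integration and the multipliers are imaginary. The homogenization behind the bordered matrix also makes the resulting integrand \emph{algebraic}, which is what allows exponential accuracy.

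We proceed as follows. Section~\ref{sec:dual} derives the dual integral. In Section~\ref{sec:alg} we first prove that bounded semialgebraic functions of a fixed number of variables can be integrated to $b$ bits in polynomial time. We then apply this to the dual integral, pass from additive to relative error, and recover samples. Section~\ref{sec:inst} treats specific instances and shows that neither the number nor the degree of the constraints can be left unrestricted.

\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean norm, $\omega_n=\pi^{n/2}/\Gamma(n/2+1)\le 2^n$ for the volume of the unit ball, and $\clip(u)=\min\{1,\max\{0,u\}\}$. A \emph{description} of a semialgebraic set is a quantifier-free formula whose polynomials have integer coefficients and are written densely. A function is described through its graph. The \emph{size} of an input is its total bit length, with $R$ and $K$ in binary. By $\poly$ we mean a polynomial in the size and in $b$ that depends only on the parameters declared fixed. Transposes of complex matrices involve no conjugation.

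\section{Duality theory for integrals over quadratic maps}\label{sec:dual}

\subsection{The dual function and the bordered matrix}

Fix $\Lambda,h>0$ and put $w(x):=1+\|x\|^2/\Lambda^2$. Given a level $y\in\R^k$, we attach imaginary multipliers $\ii t_j$ to the equations $q_j(x)=y_j$ and form the Lagrangian
\begin{equation}\label{Lag}
L(x;t,y):=w(x)+h\|t\|_1+\ii\sum_{j=1}^k t_j\,(q_j(x)-y_j)
=\begin{bmatrix}1\\x\end{bmatrix}^T
\begin{bmatrix}c(t,y)&g(t)^T\\ g(t)&H(t)\end{bmatrix}
\begin{bmatrix}1\\x\end{bmatrix}.
\end{equation}
Here
\[
H(t)=\Lambda^{-2}I+\ii\sum_j t_jH_j,\qquad g(t)=\ii\sum_jt_jg_j,\qquad c(t,y)=1+h\|t\|_1+\ii\sum_jt_j(c_j-y_j).
\]
Let $B(t,y)$ be the bordered matrix in \eqref{Lag}, and let $\lambda_1(t),\ldots,\lambda_n(t)$ be the eigenvalues of the real symmetric matrix $\sum_jt_jH_j$. We set
\begin{equation}\label{D}
D(t):=\det H(t),\qquad D(t)^{1/2}:=\prod_{i=1}^n\big(\Lambda^{-2}+\ii\lambda_i(t)\big)^{1/2},
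\end{equation}
with principal square roots in the product. Thus $D^{1/2}$ is a continuous square root of $D$, and $|D|\ge\Lambda^{-2n}$. The \emph{dual function} is the Schur complement
\[
d(t,y):=c(t,y)-g(t)^TH(t)^{-1}g(t)=\det B(t,y)/D(t),
\]
and the \emph{dual kernel} is
\[
\Phi(t,y):=D(t)^{-1/2}\,d(t,y)^{-k-1}.
\]

\begin{lem}[Properties of the dual function]\label{lem:d}
For all $t,y\in\R^k$ we have $\re d(t,y)\ge 1+h\|t\|_1$. Hence $|\Phi(t,y)|\le\Lambda^n(1+h\|t\|_1)^{-k-1}$.
\end{lem}
\begin{proof}
Let $z=(1,-H(t)^{-1}g(t))$. Then $Bz=(d,0)$, so that $d=\bar z^TBz$. The real and imaginary parts of $B$ are real symmetric, and $\re B={\rm diag}(1+h\|t\|_1,\Lambda^{-2}I)$. Therefore $\re d=\bar z^T(\re B)z\ge1+h\|t\|_1$. The second claim follows from this and $|D|\ge\Lambda^{-2n}$.
\end{proof}

\subsection{Strong duality}

Let $P_h(z):=\prod_{j=1}^k\frac{h}{\pi(h^2+z_j^2)}$ be the product Cauchy density on $\R^k$.

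\begin{theorem}[Strong duality for integrals]\label{thm:dual}
Let $F:\R^k\to\R$ be bounded and measurable with compact support. Then
\begin{equation}\label{dual}
\int_{\R^n}(P_h*F)(q(x))\,w(x)^{-\frac n2-1}\,dx=\gamma\int_{\R^k}\int_{\R^k}F(y)\,\re\Phi(t,y)\,dt\,dy,
\qquad \gamma:=\frac{\omega_n\,k!}{(2\pi)^k}.
\end{equation}
\end{theorem}
\begin{proof}
Fix $y$ and consider
\[
J(y):=\int_0^\infty\int_{\R^n}\int_{\R^k}u^{\frac n2+k}\,e^{-uL(x;t,y)}\,dt\,dx\,du.
\]
The modulus of the integrand is $u^{n/2+k}e^{-u(w(x)+h\|t\|_1)}$. Its integral over $(x,t)$ is a constant multiple of $e^{-u}$, so we may integrate in any order.

We first integrate in $t$. Since $\int_\R e^{-u(h|\tau|+\ii\tau z)}d\tau=\frac{2h}{u(h^2+z^2)}$, we obtain
\begin{align*}
J(y)&=(2\pi)^k\int_{\R^n}P_h(q(x)-y)\int_0^\infty u^{\frac n2}e^{-uw(x)}\,du\,dx\\
&=(2\pi)^k\,\Gamma(\tfrac n2+1)\int_{\R^n}P_h(q(x)-y)\,w(x)^{-\frac n2-1}\,dx.
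\end{align*}

We next integrate in $x$ instead. A real orthogonal change of variables diagonalizes $H(t)$, and its diagonal entries have positive real part. The one-dimensional Gaussian integral then gives
\[
\int_{\R^n}e^{-uL(x;t,y)}dx=(\pi/u)^{\frac n2}\,D(t)^{-1/2}\,e^{-u\,d(t,y)},
\]
with the branch in \eqref{D}. As $\re d>0$, we have $\int_0^\infty u^ke^{-ud}du=k!\,d^{-k-1}$. Hence $J(y)=\pi^{n/2}k!\int_{\R^k}\Phi(t,y)\,dt$.

Equate the two expressions for $J(y)$, take real parts, multiply by $F(y)$ and integrate in $y$.
\end{proof}

\begin{remark}
Take $k=1$ and $q_1=\|x\|^2$. In \eqref{Lag}, replace $w(x)+h\|t\|_1$ by $2g^Tx+x^THx$ and $\ii t_1$ by $-\lambda$. Then $d$ becomes $\lambda y-g^T(H-\lambda I)^{-1}g$, the Lagrange dual function used in \cite{ZP}. In the proof above, $u$ plays the role of the squared homogenizing coordinate. Integrating over it turns the oscillating factor $e^{-d}$ of the usual inversion formula into the rational function $d^{-k-1}$.
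\end{remark}

\section{An algorithm based on the dual integral}\label{sec:alg}

\subsection{Quadrature in fixed dimension}

The right side of \eqref{dual} has only $2k$ variables. We will need it to exponential accuracy over a box of exponential size, so a uniform grid is of no use. In this subsection we prove a general quadrature theorem.

The closest results we know are the following. Lairez, Mezzarobba and Safey El Din \cite{LMS} compute the volume of a given semialgebraic set in time quasi-linear in the precision. We need, in addition, a bound polynomial in the degrees and coefficient lengths. Saye \cite{Saye} builds high-order rules by eliminating one variable at a time, as we do below. Our estimate of high derivatives from their monotonicity is borrowed from the theory of Yomdin--Gromov parametrizations \cite{Yomdin,BNZ}.

We use the following facts from \cite{Collins} and \cite[Chapters~5, 10 and 11]{BPR}. When the total number of variables is fixed, each of these tasks takes time polynomial in the size of its input.
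\begin{enumerate}[{\rm (a)}]
\item Eliminating the quantifiers from a first-order formula over $\R$.
\item Computing a cylindrical algebraic decomposition (CAD) on whose cells each polynomial of a given finite family has constant sign. The output includes the induced decompositions in lower dimensions, a description of every cell, and a rational point of every open cell.
\item Approximating the real roots of an integer polynomial, with multiplicities, to a number of bits given in unary.
\end{enumerate}

\begin{lem}[A universal rule in one variable]\label{lem:rule}
For every $r\ge2$ one can compute, in time polynomial in $r$, at most $24r^2$ rational nodes $\theta_i\in(0,1)$ and rational weights $w_i$ with the following property. If $\psi:(0,1)\to[-1,1]$ is smooth and neither $\psi^{(r)}$ nor $\psi^{(r+1)}$ changes sign, then
\[
\Big|\int_0^1\psi-\sum_iw_i\psi(\theta_i)\Big|\le3\cdot2^{-r}.
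\]
\end{lem}
\begin{proof}
The sign conditions make $|\psi^{(r)}|$ monotone. Let $\theta\in(0,1)$ and $0<\delta'<\delta(\theta):=\min\{\theta,1-\theta\}$. On one of the two intervals of length $\delta'$ with endpoint $\theta$, we have $|\psi^{(r)}|\ge|\psi^{(r)}(\theta)|$. The $r$-th finite difference of $\psi$ across this interval, with step $\delta'/r$, equals $(\delta'/r)^r\psi^{(r)}(\xi)$ for some $\xi$ in the interval. It also has modulus at most $2^r$. Letting $\delta'\uparrow\delta(\theta)$, we get
\begin{equation}\label{deriv}
|\psi^{(r)}(\theta)|\le\big(2r/\delta(\theta)\big)^r.
\end{equation}

Discard $(0,2^{-r})$ and $(1-2^{-r},1)$, at a cost of at most $2\cdot2^{-r}$. Cut each interval $[2^{-j-1},2^{-j}]$, $1\le j<r$, and its mirror image about $1/2$, into $12$ equal pieces. On a piece of length $\ell$ we have $\delta\ge12\ell$. By \eqref{deriv} and the interpolation remainder formula, the polynomial interpolating $\psi$ at $r$ equally spaced points of the piece differs from $\psi$ there by at most
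\[
\frac{\ell^r}{r!}\Big(\frac{r}{6\ell}\Big)^r\le(e/6)^r\le2^{-r}.
\]
Integrating these interpolants defines the rule. Its weights are integrals of Lagrange basis polynomials, and are computable exactly in time polynomial in $r$.
\end{proof}

\begin{theorem}[Semialgebraic quadrature]\label{thm:quad}
Fix $m$. Given a description of a semialgebraic function $G:(0,1)^m\to[-1,1]$ and an integer $b\ge1$, one can compute $\int G$ to within $2^{-b}$ in time $\poly$.
\end{theorem}
\begin{proof}
We use induction on $m$. For $m=0$, $G$ is a number defined by a formula in one variable, and (b) and (c) apply.

Let $m\ge1$ and $r=b+3$. Write the coordinates of the graph as $(t,s,z)\in\R^{m-1}\times\R\times\R$. Let $\mathcal P$ consist of the polynomials in the description of $G$ and all their derivatives in $z$. For $P\in\mathcal P$, define $Q_{P,1}=-P_s$ and
\[
Q_{P,j+1}=P_z\big(P_z\,\partial_sQ_{P,j}-P_s\,\partial_zQ_{P,j}\big)-(2j-1)\,Q_{P,j}\big(P_zP_{zs}-P_sP_{zz}\big).
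\]
If $z(t,s)$ is a smooth solution of $P=0$ along which $P_z\ne0$, implicit differentiation gives
\begin{equation}\label{implicit}
\partial_s^jz=Q_{P,j}\big/P_z^{2j-1}.
\end{equation}
Each step of the recursion increases the degree and the coefficient length by an additive polynomial amount. Thus $Q_{P,r}$ and $Q_{P,r+1}$ can be computed in time $\poly$. Compute a CAD of $\R^{m+1}$, in the variable order $(t,s,z)$, adapted to all $P$, $Q_{P,r}$ and $Q_{P,r+1}$ with $P\in\mathcal P$.

The graph of $G$ is a union of cells. Hence, up to a null set, $(0,1)^m$ is a union of open cells of the induced decomposition of $\R^m$. Each of them has the form
\[
C=\{(t,s):\ t\in C',\ a(t)<s<a'(t)\},\qquad0\le a<a'\le1,
\]
where $C'$ is an open cell of $\R^{m-1}$ and the graphs of $a$ and $a'$ are cells. Over $C$, the graph of $G$ is a single cell, and $G$ is continuous.

Some nonzero $P\in\mathcal P$ vanishes on this cell, since otherwise the graph would contain an open set. Choose such a $P$ of least degree in $z$. That degree is positive because $C$ is open. So $P_z$ is a nonzero member of $\mathcal P$ of smaller degree. By minimality and sign invariance, it vanishes nowhere on the cell. The implicit function theorem shows that $G$ is smooth on $C$. By \eqref{implicit}, $\partial_s^rG$ and $\partial_s^{r+1}G$ have constant signs on $C$.

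For each $t\in C'$ we can therefore apply Lemma~\ref{lem:rule} to $\theta\mapsto G\big(t,a(t)+\theta(a'(t)-a(t))\big)$. Define $G_{C,i}:(0,1)^{m-1}\to[-1,1]$ to be zero outside $C'$, and
\[
G_{C,i}(t):=\big(a'(t)-a(t)\big)\,G\big(t,a(t)+\theta_i(a'(t)-a(t))\big)\qquad(t\in C').
\]
Integrating the error bound of the lemma over $C'$ and summing over the cells, we obtain
\begin{equation}\label{recursion}
\Big|\int G-\sum_C\sum_iw_i\int G_{C,i}\Big|\le3\cdot2^{-r}\sum_C\vol C<2^{-b-1}.
\end{equation}

The sum $\sum_{C,i}w_iG_{C,i}$ may have exponential algebraic degree, so we do not form it. We integrate its terms separately. The graph of one $G_{C,i}$ is defined from those of $a$, $a'$ and $G$ with a constant number of quantified variables. By (a), a description of it can be computed in time $\poly$. There are $\poly$ terms in \eqref{recursion}, and $|w_i|\le2^{\poly}$. It thus suffices to compute each $\int G_{C,i}$ to $\poly$ bits, which the induction hypothesis does in time $\poly$.
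\end{proof}

By rescaling, Theorem~\ref{thm:quad} also applies to a function on any rational box, provided a bound on its modulus is part of the input.

\subsection{Evaluating the dual integral}

Throughout this subsection, $k$ is fixed, $q$ has rational coefficients, and integers $R,K\ge1$ are given. We consider a semialgebraic function $F:\R^k\to[0,1]$ such that
\begin{equation}\label{Fhyp}
F\text{ is $K$-Lipschitz for }\|\cdot\|_1,\qquad 1_S(x)F(q(x))=0\ \text{ whenever }\|x\|\ge R.
\end{equation}
We first absorb the constraints into $F$.

\begin{lem}[Removing the constraints]\label{lem:ramp}
Suppose that \eqref{Fhyp} holds. In time $\poly$ one can construct integers $\widetilde K,Y\le2^{\poly}$ and a semialgebraic $\widetilde K$-Lipschitz function $\widetilde F:\R^k\to[0,1]$, supported in $[-Y,Y]^k$, such that
\[
0\le\widetilde F\circ q\le1_S\cdot F\circ q,\qquad\int_{\R^n}\big(1_S\cdot F\circ q-\widetilde F\circ q\big)\,dx\le2^{-b}.
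\]
\end{lem}
\begin{proof}
Choose $Y\ge1+\max_{\|x\|\le R}\|q(x)\|_\infty$. For $\delta>0$, put
\[
\widetilde F(y):=\max\big\{0,\ \min\{F(y),\ Y-\|y\|_\infty,\ -y_1/\delta,\ldots,-y_l/\delta\}\big\}.
\]
This function is Lipschitz with constant $\max\{K,1/\delta\}$, and the pointwise inequalities hold. The two sides can differ only where $\|x\|<R$ and $-\delta<q_j(x)<0$ for some $j\le l$.

Let $M$ be a positive integer such that every $Mq_j$ has integer coefficients, and take $\delta\le1/M$. If $q_j$ is constant, the set in question is empty. Otherwise there is a vector $e$, equal to a coordinate vector or a sum of two, with the following property. For every $x$, the polynomial $\tau\mapsto Mq_j(x+\tau e)$ is nonconstant and its leading coefficient is a nonzero integer. Then $|q_j(x+\tau e)|<\delta$ forces $\tau$ to lie within $\sqrt{M\delta}$ of one of at most two complex roots. By Fubini's theorem, the set in question has volume at most $6\sqrt{M\delta}\,(2R)^{n-1}$. A choice $\delta=2^{-\poly}$ therefore suffices.
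\end{proof}

\begin{theorem}[Additive accuracy]\label{thm:add}
Suppose that \eqref{Fhyp} holds. Then $\int_SF(q(x))\,dx$ can be computed to within $2^{-b}$ in time $\poly$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:ramp}, it suffices to approximate $I:=\int_{\R^n}\widetilde F(q(x))\,dx$. We compare $I$ with
\begin{equation}\label{trunc}
I':=\gamma\int_{[-Y,Y]^k}\int_{[-T,T]^k}\widetilde F(y)\,\re\Phi(t,y)\,dt\,dy.
\end{equation}
There are three errors.
\begin{enumerate}[{\rm (i)}]
\item The integrand of $I$ vanishes for $\|x\|\ge R$. Multiplying it by $w^{-n/2-1}$ therefore changes $I$ by at most $(2R)^n(\frac n2+1)R^2/\Lambda^2$.
\item We have $|\widetilde F(y-z)-\widetilde F(y)|\le\sum_j\min\{1,\widetilde K|z_j|\}$, and $P_h$ gives mass at most $\sqrt h$ to $\{|z_j|>\sqrt h\}$. Hence $\|P_h*\widetilde F-\widetilde F\|_\infty\le2k\widetilde K\sqrt h$. Since $\int w^{-n/2-1}dx=\omega_n\Lambda^n$, replacing $\widetilde F$ by $P_h*\widetilde F$ costs at most $2k\widetilde K\sqrt h\,(2\Lambda)^n$.
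\item We have now reached the left side of \eqref{dual} for $\widetilde F$. By Theorem~\ref{thm:dual} and Lemma~\ref{lem:d}, it differs from $I'$ by at most
\[
\gamma(2Y)^k\Lambda^n\int_{\|t\|_\infty>T}(h\|t\|_\infty)^{-k-1}dt=\gamma(2Y)^k\Lambda^n\,k2^k\,h^{-k-1}/T.
\]
\end{enumerate}
Choose $\Lambda$, then $1/h$, then $T$, as powers of two bounded by $2^{\poly}$, so that each error is at most $2^{-b-3}$.

The integrand in \eqref{trunc} is bounded by $\Lambda^n$. To apply Theorem~\ref{thm:quad}, we need a description of it. The determinant $D$ is a polynomial of degree at most $n$ in $t$. Likewise, $\det B$ is a polynomial of degree at most $n+2$ in $t$, $y$ and $\|t\|_1$. The number of variables is fixed, so both can be computed by interpolation in time $\poly$. It remains to identify the branch of $D^{1/2}$.

Compute a CAD of $\R^k$ adapted to $\im D$. If $\im D$ is the zero polynomial, then $D>0$ everywhere, because $D$ never vanishes and $D(0)>0$. Otherwise $\im D$ has no zero on any open cell. In both cases the principal square root of $D$ is continuous on each open cell. It therefore agrees with $D^{1/2}$ up to a sign that is constant on the cell. At a rational point $t$ of the cell, this sign is $(-1)^\kappa$, where $\kappa$ is the integer defined by
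\[
2\pi\kappa=\sum_{i=1}^n\arctan\big(\Lambda^2\lambda_i(t)\big)-{\rm Arg}\,D(t).
\]
We find $\kappa$ by approximating the roots $\lambda_i(t)$ of the characteristic polynomial to within $1/(n\Lambda^2)$, using (c).

Redefine the integrand to be zero when $t$ lies in no open cell, which changes it only on a null set. It is now defined by a formula of length $\poly$ in a fixed number of variables, and (a) yields a description. Theorem~\ref{thm:quad} with $m=2k$ evaluates the integral in \eqref{trunc} to any polynomial number of bits. The constant $\gamma$ can be computed to the same accuracy.
\end{proof}

\subsection{Relative accuracy}

To obtain relative error, we need to know that a nonempty set of the form \eqref{setS} is not too small. We use the following consequence of \cite[Theorem~1.2]{GP}. Consider a system of a fixed number of quadratic equations with integer coefficients, in any number of variables. If it has a real solution, then it has one given by a real univariate representation whose degree and coefficient length are polynomial in the size. By the standard root bounds, the coordinates of that solution have modulus at most $2^{\poly}$.

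\begin{lem}[Inscribed ball]\label{lem:ball}
Fix $l$. If a set defined by $l$ strict quadratic inequalities with rational coefficients is nonempty, then it contains a ball of radius $2^{-\sigma}$ whose center has norm at most $2^\sigma$. Here $\sigma$ is polynomial in the size.
\end{lem}
\begin{proof}
The system $q_j(x)+s_j^2=0$, $s_jv_j=1$, $j=1,\ldots,l$, is solvable. Hence it has a solution bounded by $2^{\poly}$. For this solution, $q_j(x)=-v_j^{-2}\le-2^{-\poly}$. Each $q_j$ is $2^{\poly}$-Lipschitz on the unit ball around $x$, and the claim follows.
\end{proof}

\begin{theorem}[Computing $Z$]\label{thm:Z}
Fix $k$, and suppose that Assumptions~\ref{as:one} and \ref{as:two} hold. There is a deterministic algorithm that, in time $\poly$, either reports that $S$ is empty or computes $\log Z$ to within $2^{-b}$.
\end{theorem}
\begin{proof}
Suppose for now that $S\ne\emptyset$, and let $v:=\inf_S\rho\circ q$. We claim that
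\begin{equation}\label{nu}
\vol\{x\in S:\ \rho(q(x))<v+2\}\ge\nu
\end{equation}
for a number $\nu=2^{-\poly}$ that depends only on the size. Pick $x_0\in S$ with $\rho(q(x_0))<v+1$. Enclose $q(x_0)$ in an open cube of side $1/(kK)$ whose vertices have coordinates in $(2kK)^{-1}\mathbb Z$. On this cube, $\rho<v+2$. The points of $S$ that $q$ maps into the cube form a nonempty set defined by $l+2k$ strict quadratic inequalities of polynomial size. Lemma~\ref{lem:ball} gives \eqref{nu}.

We next locate $v$. Compute an integer $U\le2^{\poly}$ that bounds $|\rho\circ q|$ on $\{\|x\|\le R\}$. For an integer $s$, use Theorem~\ref{thm:add} to estimate $\int_S\clip(s-\rho(q(x)))\,dx$ to within $\nu/4$. Say that $s$ \emph{passes} if the estimate is at least $\nu/2$. If $S$ is empty, no $s$ passes. Otherwise, every $s\le v$ fails and, by \eqref{nu}, every $s\ge v+3$ passes. Testing $s=U+3$ thus decides whether $S$ is empty.

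If it is not, bisection on $[-U,U+3]$ finds an $s$ that fails while $s+1$ passes. Then $s_0:=s-3$ satisfies $s_0<v<s_0+4$. Consequently,
\begin{equation}\label{f}
f(x):=1_S(x)\,e^{s_0-\rho(q(x))}\quad\text{satisfies}\quad0\le f\le1,\qquad\int f\ge e^{-6}\nu.
\end{equation}
Since $\log Z=-s_0+\log\int f$, it remains to compute $\int f$ to $\poly$ bits.

For an integer $N\ge1$, let $p_N$ be the Taylor polynomial of $e^{-u}$ of degree $8N-1$. Its error on $[0,N]$ is at most $N^{8N}/(8N)!\le e^{-N}$, and $|p_N'|\le e^N$ there. Define
\begin{equation}\label{FN}
F(y):=\clip\Big(p_N\big(\min\{N,\max\{0,\rho(y)-s_0\}\}\big)\Big).
\end{equation}
This function is semialgebraic and $Ke^N$-Lipschitz, and $|F\circ q-f|\le2e^{-N}$ on $S$. Take $N=\poly$ large enough and apply Theorem~\ref{thm:add} to $F$.
\end{proof}

\subsection{Sample recovery}

We now reduce sampling to integration, in the manner of \cite{JVV}. Confining every coordinate to an interval would add $n$ constraints. We avoid this by substituting numerical values for the coordinates already drawn.

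\begin{theorem}[Sampling from $\mu$]\label{thm:sample}
Fix $k$, and suppose that Assumptions~\ref{as:one} and \ref{as:two} hold and that $S\ne\emptyset$. There is a randomized algorithm that runs in time $\poly$ and outputs a dyadic cube. The law of a uniform point of this random cube is within $2^{-b}$ of $\mu$ in total variation.
\end{theorem}
\begin{proof}
We may assume that $R$ is a power of two. Let $\epsilon=2^{-b-2}$, and let $f$ be as in \eqref{f}, so that $\mu$ has density $f/\|f\|_1$. By \eqref{f}, \eqref{FN} and Lemma~\ref{lem:ramp}, we can construct $\widetilde f=\widetilde F\circ q$ that vanishes outside $S$ and satisfies $\|f-\widetilde f\|_1\le\epsilon\|f\|_1$. On $[-R,R]^n$, the function $\widetilde f$ is Lipschitz for $\|\cdot\|_\infty$ with a known constant $K_1\le2^{\poly}$.

Divide $[-R,R]^n$ into cubes of side $\tau$, a power of two, and put $\eta:=K_1\tau$. Let $\widehat f$ be constant on each cube and equal there to the value of $\widetilde f$ at the lowest corner. Then $|\widehat f-\widetilde f|\le\eta$. We require
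\begin{equation}\label{tau1}
(2R)^n\eta\le\epsilon\|f\|_1.
\end{equation}
This gives $\|f-\widehat f\|_1\le2\epsilon\|f\|_1$. Hence the law $\widehat\mu$ with density proportional to $\widehat f$ is within $2\epsilon$ of $\mu$.

Form a binary tree of boxes by halving the range of $x_1$ until it has length $\tau$, then that of $x_2$, and so on. Its depth is $N=n\log_2(2R/\tau)$. Let $m(V)$ be the mean of $\widehat f$ over a box $V$ of the tree. In $V$, some initial coordinates $x_1,\ldots,x_{j-1}$ lie in intervals of length $\tau$, the coordinate $x_j$ lies in an interval $(a,a')$, and the others are unrestricted.

Fix $x_1,\ldots,x_{j-1}$ at their left endpoints. The mean of $\widetilde f$ over the resulting slice of $V$ is within $\eta$ of $m(V)$. Up to a known factor, this mean is an integral of the kind treated in Theorem~\ref{thm:add}. Indeed, the restricted quadratics have rational coefficients, and there is one additional quadratic, for the constraint $(x_j-a)(x_j-a')<0$. We can thus estimate $m(V)$ to within $2\eta$. Adding $3\eta$, we obtain $m'(V)$ with $0<m'(V)-m(V)\le5\eta$.

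The algorithm starts at the root $V_*$. From a box $V$ it moves to one of the children $V_0,V_1$, with probabilities proportional to $m'(V_0)$ and $m'(V_1)$, and it outputs the leaf that it reaches. With $m$ in place of $m'$, this walk would sample $\widehat\mu$ exactly. The exact walk visits a box $V$ of depth $i$ with probability $2^{-i}m(V)/m(V_*)$. When $m(V)>0$, the transition probabilities of the two walks at $V$ differ by at most
\[
\frac{5\eta}{m(V_0)+m(V_1)}\le\frac{3\eta}{m(V)}.
\]
There are $2^i$ boxes of depth $i$. So the two walks can be coupled to disagree with probability at most $3N\eta/m(V_*)$.

By \eqref{f} and \eqref{tau1}, $m(V_*)\ge\frac12(2R)^{-n}e^{-6}\nu$. Hence some $\tau=2^{-\poly}$ satisfies both \eqref{tau1} and $3N\eta/m(V_*)\le\epsilon$. Rounding each transition probability to a dyadic number within $\epsilon/N$ costs a further $\epsilon$. The total error is at most $4\epsilon=2^{-b}$.
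\end{proof}

Algorithm~\ref{alg} collects the steps. The degree of the polynomial bound grows rapidly with $k$, because Theorem~\ref{thm:quad} nests $2k$ cylindrical decompositions. We make no claim of practical efficiency.

\begin{algorithm}[h]
\caption{Integration and sampling for \eqref{Z}}\label{alg}
\begin{enumerate}
\item \textbf{Dual integration} (subroutine). Given $F$, form $\widetilde F$ as in Lemma~\ref{lem:ramp}. Compute $\det H(t)$, $\det B(t,y)$ and the branch of $D^{1/2}$. Evaluate \eqref{trunc} by the recursion \eqref{recursion}.
\item \textbf{Initialization.} Use Step 1 to test whether $S$ is empty and to find $s_0$ by bisection.
\item \textbf{Integral.} Apply Step 1 to \eqref{FN}, and return the logarithm of the result minus $s_0$.
\item \textbf{Sample.} Descend the tree in the proof of Theorem~\ref{thm:sample}, calling Step 1 twice per level.
\end{enumerate}
\end{algorithm}

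\section{Specific instances: volumes and beyond}\label{sec:inst}

\subsection{Volumes and Gaussian measures}

\begin{cor}\label{cor:vol}
Fix $k$, and let $A\subseteq\R^n$ be a Boolean combination of $k$ quadratic inequalities with rational coefficients. Consider either the standard Gaussian measure, or Lebesgue measure on a ball of given integer radius about the origin. In time $\poly$ one can decide whether $A$ has positive measure. If it does, one can compute the logarithm of its measure to within $2^{-b}$, and sample the measure conditioned on $A$ in the sense of Theorem~\ref{thm:sample}.
\end{cor}
\begin{proof}
Inequalities involving a constant polynomial can be evaluated directly. Up to a null set, $A$ is then a disjoint union of at most $2^k$ sets defined by strict inequalities, and we may treat these one at a time. For Lebesgue measure, add the ball constraint and take $\rho=0$.

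For the Gaussian measure, Lemma~\ref{lem:ball} shows that a nonempty piece has measure at least $\exp(-2^{\poly})$. The Gaussian mass of $\{\|x\|\ge R\}$ is at most $2^{n/2}e^{-R^2/4}$. Thus, for some $R=2^{\poly}$, adding the constraint $q_1(x):=\|x\|^2-R^2<0$ changes the measure of the piece by a relative amount at most $2^{-b-3}$. Now apply Theorems~\ref{thm:Z} and \ref{thm:sample} with $\rho(y)=(y_1+R^2)/2$.
\end{proof}

In particular, the volume of any intersection, union or difference of a fixed number of ellipsoids can be computed to $b$ significant bits in deterministic polynomial time.

\subsection{Regularized models and directional distributions}

Consider the model of \cite[Section~4.2]{ZP}, which minimizes $2g^Tx+x^THx+\frac Mp\|x\|^p$ subject to $\|x\|^2\le s$. Let $p>2$ be a fixed rational number and let the other data be rational. Take $q_1=\|x\|^2-s$, $q_2=2g^Tx+x^THx$, $l=1$ and
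\[
\rho(y)=\beta\Big(y_2+\tfrac Mp\big(\min\{s,\max\{0,y_1+s\}\}\big)^{p/2}\Big).
\]
Assumptions~\ref{as:one} and \ref{as:two} hold. So Theorems~\ref{thm:Z} and \ref{thm:sample} apply at every rational inverse temperature $\beta>0$, at a cost polynomial in the bit length of $\beta$. They continue to apply after any fixed number of quadratic constraints is added.

The next result covers the Fisher--Bingham distribution on the sphere ($p=1$) and its matrix analogues, with no restriction on the parameters.

\begin{cor}
Fix $p$. Let $\varphi$ be a quadratic polynomial on $\R^{n\times p}$ with rational coefficients, where $n\ge p$. Let $dU$ be the invariant probability measure on $\{U:U^TU=I_p\}$. In time $\poly$ one can compute $\log\int e^{-\varphi(U)}dU$ to within $2^{-b}$. One can also generate a dyadic cube such that the polar factor of a uniform point of it has law within $2^{-b}$, in total variation, of the law proportional to $e^{-\varphi(U)}dU$.
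\end{cor}
\begin{proof}
For $0<\delta\le1/(2p)$, let $S$ be the set of $X\in\R^{n\times p}$ for which every entry of $X^TX-I_p$ lies in $(-\delta,\delta)$. It is bounded and is defined by $p(p+1)$ quadratic inequalities. It is also invariant under left multiplication by orthogonal matrices. Hence the polar factor $U(X)=X(X^TX)^{-1/2}$ maps the uniform distribution on $S$ to $dU$.

Moreover, $\|X-U(X)\|_F\le\|X^TX-I_p\|_F\le p\delta$ on $S$. For some $\delta=2^{-\poly}$ we therefore have $|\varphi(X)-\varphi(U(X))|\le2^{-b-3}$ on $S$. Apply Theorem~\ref{thm:Z} to $\int_Se^{-\varphi}$ and to $\vol S$, and subtract the logarithms. For the sample, apply Theorem~\ref{thm:sample} to the first of these integrals.
\end{proof}

\subsection{The number and the degree of the constraints}

Neither restriction on $S$ can be dropped, under the usual complexity assumptions.

First, computing the volume of $\{x\in[0,1]^n:a^Tx\le a_0\}$ for positive integers $a_0,\ldots,a_n$ is \#P-hard \cite{DF}. That volume is an integer multiple of $1/(n!\,a_1\cdots a_n)$, so polynomially many bits determine it. Hence no algorithm as in Theorem~\ref{thm:Z} is polynomial in $k$ as well, unless ${\rm FP}=\#{\rm P}$.

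Second, it is NP-hard to decide whether a quartic form $\varphi$ takes a negative value \cite{MK}. This is the question of whether $\{x:\|x\|<1,\ \varphi(x)<0\}$ has positive volume. So a single quartic constraint rules out any polynomial-time relative approximation, unless ${\rm P}={\rm NP}$.

\end{document}
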